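\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{The Hofer question for tame symplectic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hofer asked whether $\B^2(1)\times\R^{2(n-1)}$ embeds symplectically into
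$\B^{2(n-1)}(R)\times\R^2$ for some $R$. By work of Guth and of
Pelayo--V\~u Ng\d{o}c it does, and so there are no intermediate symplectic
capacities. We show that both conclusions are reversed for embeddings which
are semialgebraic, or definable in an o-minimal structure, or Lipschitz.
For these a sharp middle-dimensional nonsqueezing theorem holds: if
$U\times\R^{2N}$ embeds into $V\times\R^{2N}$, with $U$ connected and $V$
bounded, then $\vol(U)\leq\vol(V)$. We also find how complicated a smooth
embedding has to be in order to violate this inequality. Over a ball of
radius $S$ in $\R^{2N}$ its graph must meet some affine subspace
transversally at least $cS^2$ times, and this rate is attained.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Equip $\R^{2n}$ with the symplectic form
$\omega_0=\sum_{i=1}^n\dd x_i\wedge\dd y_i$. A \emph{symplectic embedding}
between open subsets of $\R^{2n}$ is a smooth embedding $F$ with
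$F^*\omega_0=\omega_0$. We write $\B^{2n}(R)$ for the open ball of radius $R$
centered at the origin, and
\[
{\rm Z}_d(R):=\B^{2d}(R)\times\R^{2(n-d)},\qquad 1\leq d\leq n .
\]
Two restrictions on symplectic embeddings are classical. They preserve the
$2n$-dimensional volume. By Gromov's Nonsqueezing Theorem \cite{Gr}, they
also cannot take $\B^{2n}(1)$ into ${\rm Z}_1(R)$ when $R<1$, which is a
statement about $2$-dimensional area. This paper is about the dimensions in
between.

\subsection{Embeddings}

Hofer \cite{Ho} asked whether ${\rm Z}_1(1)$ embeds symplectically into
${\rm Z}_{n-1}(R)$ for some $R$. Guth \cite{Gu} constructed such embeddings
for all bounded parts of ${\rm Z}_1(1)$, with $R$ independent of the part.
Hind and Kerman \cite{HK} found the best constant for the target
${\rm Z}_2(R)$, and Pelayo and V\~u Ng\d{o}c \cite{PV} embedded the whole
cylinder. In particular, the volume obstruction to embedding an open set
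$U\subset\R^{2d}$ into another one $V$ may be lost when both are multiplied
by $\R^{2N}$. This is the starting point of the stabilized embedding problem,
see \cite{Hi,CH,MSi}.

The embedding of \cite{PV} is the result of infinitely many corrections, and
Guth's maps fold more and more as the domain grows. We show that this cannot
be avoided. Call a symplectic embedding \emph{tame} if it has one of the
following two properties:
\begin{itemize}
\item[(D)] it is definable in an o-minimal structure on the real field, for
instance it is semialgebraic (see Section~\ref{sec:cap});
\item[(L)] its derivative is bounded.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $d,N\geq1$ and let $U,V\subset\R^{2d}$ be open, with $U$ connected and
$V$ bounded. If there is a tame symplectic embedding of $U\times\R^{2N}$
into $V\times\R^{2N}$, then
\[
\vol(U)\leq\vol(V).
\]
\end{theorem}

The inequality is sharp, as $U=V$ shows. It contains no constant depending on
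the degree of the embedding or on the size of its derivative. In particular
Hofer's cylinders are completely rigid.

\begin{corollary}\label{cor:cyl}
Let $1\leq k,d\leq n$. There is a tame symplectic embedding of
${\rm Z}_k(r)$ into ${\rm Z}_d(R)$ if and only if
${\rm Z}_k(r)\subset{\rm Z}_d(R)$, that is, $k\geq d$ and $r\leq R$.
\end{corollary}

The middle-dimensional nonsqueezing theorems that we know of are local: they
concern the shadow of a ball under a map which is linear, or close to a
linear one. See Abbondandolo--Matveyev \cite{AM} and
Abbondandolo--Benedetti \cite{AB}. Theorem~\ref{thm:main} has no smallness
assumption, and uses the large size of the stabilizing factor instead. The
role of Lipschitz constants in the $2$-dimensional Nonsqueezing Theorem was
studied by Sackel, Song, Varolgunes and Zhu \cite{SSVZ}.

\subsection{Capacities}

A symplectic $d$-capacity is a monotone and conformal invariant which is
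positive on balls, finite on ${\rm Z}_d(1)$ and infinite on
${\rm Z}_{d-1}(1)$. For $1<d<n$ it is called an \emph{intermediate
capacity}. The embedding of \cite{PV} rules out intermediate capacities on
every category in which that embedding, and its products with identity maps,
are morphisms.

\begin{theorem}\label{thm:cap}
For every $1\leq d\leq n$ there is a symplectic $d$-capacity $c_d$ on the
category of open subsets of $\R^{2n}$ and symplectic embeddings with bounded
derivative. There is also one on the category of definable open sets and
definable symplectic embeddings, for each o-minimal structure. In both cases
$c_d(\B^{2n}(1))=c_d({\rm Z}_d(1))=1$, and
\begin{equation}\label{eq:capvol}
c_d(U\times\R^{2(n-d)})\geq
\left(\frac{\vol(U)}{\vol(\B^{2d}(1))}\right)^{1/d}
\end{equation}
for every connected open set $U\subset\R^{2d}$ (definable, in the second
case).
\end{theorem}

\begin{remark}
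Theorem~\ref{thm:main} follows from a statement about arbitrary smooth
embeddings, Theorem~\ref{thm:lower}, which is sharp in order of magnitude by
Theorem~\ref{thm:upper}. The proofs are elementary. They give the volume
inequality only: we do not prove that $U$ embeds into $V$, see
Question~\ref{q:cancel}.
\end{remark}

\section{Symplectic capacities and tame embeddings}\label{sec:cap}

We follow the terminology of \cite{CHLS,PV}. Let $\mathcal C$ be a category
whose objects are symplectic manifolds of dimension $2n$, closed under
multiplication of the form by positive constants, and whose morphisms are
some of the symplectic embeddings between them. A \emph{symplectic
$d$-capacity} on $\mathcal C$ assigns to each object a number in $[0,\infty]$
subject to three axioms:
\begin{itemize}
\item[(1)] \emph{Monotonicity}: $c(M,\omega)\leq c(M',\omega')$ if there is a
morphism from $(M,\omega)$ to $(M',\omega')$;
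\item[(2)] \emph{Conformality}: $c(M,\lambda\omega)=\lambda c(M,\omega)$ for
$\lambda>0$;
\item[(3)] \emph{$d$-nontriviality}: $c(\B^{2n}(1))>0$,
$c({\rm Z}_d(1))<\infty$ and $c({\rm Z}_{d-1}(1))=\infty$, where
${\rm Z}_0(1):=\R^{2n}$.
\end{itemize}
In Theorem~\ref{thm:cap} the objects are the pairs $(W,\lambda\omega_0)$ with
$W\subset\R^{2n}$ open and $\lambda>0$.

An \emph{o-minimal structure} on the real field is a collection of subsets of
the spaces $\R^k$, called \emph{definable}, which contains the semialgebraic
sets, is closed under Boolean operations, products and projections, and whose
members in $\R$ are finite unions of points and intervals. A map is definable
if its graph is. The semialgebraic sets form such a structure. A larger one
is $\R_{\rm an,exp}$, which is generated by the exponential function and the
restrictions of real-analytic functions to compact cubes \cite{DM}. The only
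property that we need is \emph{uniform finiteness} \cite[Chapter~3]{vdD}: if
$A\subset\R^k\times\R^l$ is definable, the number of connected components of
the fiber $\{y:(t,y)\in A\}$ is bounded independently of $t\in\R^k$.

We measure the complexity of a smooth map as follows.

\begin{definition}
Let $F$ be a smooth map from an open subset of $\R^{2n}$ to $\R^{2n}$. Its
\emph{order} $\ord(F)\in\{1,2,\ldots,\infty\}$ is the supremum, over all
affine subspaces $A\subset\R^{4n}$ of dimension $2n$, of the number of points
at which the graph of $F$ meets $A$ transversally.
\end{definition}

A transverse intersection point is isolated, so a definable map has finite
order by uniform finiteness. By B\'ezout's theorem, a polynomial map of degree
$D\geq1$ has order at most $D^{2n}$.

\section{Embeddings of $U\times\B^{2N}(S)$ into $V\times\R^{2N}$}
\label{sec:finite}

From now on $n=d+N$.

\begin{question}\label{q:cost}
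Suppose that $\vol(U)>\vol(V)$. How complicated is a symplectic embedding of
$U\times\B^{2N}(S)$ into $V\times\R^{2N}$ when $S$ is large?
\end{question}

The next two theorems answer this question for the order.

\begin{theorem}\label{thm:lower}
Let $U,V\subset\R^{2d}$ be open, with $U$ connected, $V$ bounded and
$\vol(U)>\vol(V)$. There is $c=c(U,V,N)>0$ such that for every $S>0$, every
symplectic embedding $F\colon U\times\B^{2N}(S)\to V\times\R^{2N}$ satisfies
\[
\ord(F)\geq cS^2\qquad\text{and}\qquad \sup\|DF\|\geq cS^{1/(6N)}.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
For all $M,N\geq1$ there are a constant $C$ and a symplectic embedding
\[
F\colon\B^2(1)\times\B^2(M)\times\R^{2N}\to\B^4(6)\times\R^{2N}
\]
whose restriction $F_S$ to $\B^2(1)\times\B^2(M)\times\B^{2N}(S)$ satisfies
\[
\ord(F_S)\leq CS^2\qquad\text{and}\qquad\sup\|DF_S\|\leq CS^3
\qquad\text{for all }S\geq1 .
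\]
\end{theorem}

For $M>36$ we have $\vol(\B^2(1)\times\B^2(M))>\vol(\B^4(6))$. In that case
the least possible order is therefore comparable to $S^2$, for every $N$. The
least possible derivative lies between two powers of $S$; we have not
determined the exponent.

\subsection*{Idea of proof of Theorem~\ref{thm:lower}}

Write $F=(f,g)$, with $f$ taking values in $V$ and $g$ in $\R^{2N}$, and let
$Q\subset\R^{2N}$ be a large cube.
\begin{itemize}
\item[\,] ({\bf Step 1}). Since $f$ is bounded, it can carry little
symplectic area unless it oscillates a great deal. Hence each map
$g(x,\cdot)$ has Jacobian $1$ on average over $Q$.
\item[\,] ({\bf Step 2}). For the same reason $g(x,\partial Q)$ sweeps out
little volume when $x$ moves along a path in $U$. So the maps $g(x,\cdot)$
have essentially the same image $E$, whose volume is at most about $\vol(Q)$.
Then $F$ takes most of $U\times Q$ into $V\times E$, and we compare volumes.
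\end{itemize}
Bounding volumes by intersection numbers is a classical device of tame
geometry \cite{YC}. Neglecting the boundary of a large cube is the usual
amenability argument, as in \cite{BW}.

\subsection*{Proof of Theorems~\ref{thm:main} and~\ref{thm:cap}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The restrictions of a tame embedding to the sets $U\times\B^{2N}(S)$ have
uniformly bounded order in case (D), and uniformly bounded derivative in case
(L). If $\vol(U)>\vol(V)$, this contradicts Theorem~\ref{thm:lower} for large
$S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyl}]
An inclusion is tame. Conversely, suppose that ${\rm Z}_k(r)$ has a tame
embedding into ${\rm Z}_d(R)$. Since $\B^{2n}(r)\subset{\rm Z}_k(r)$ and
${\rm Z}_d(R)\subset{\rm Z}_1(R)$, Gromov's theorem gives $r\leq R$. If
$k<d$, the connected set $U=\B^{2k}(r)\times\R^{2(d-k)}$ has infinite volume.
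This contradicts Theorem~\ref{thm:main} if $d<n$, and the preservation of
volume if $d=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
In either category, let $c_d(W,\lambda\omega_0)$ be the infimum of the numbers
$R^2$ for which there is a morphism from $(W,\lambda\omega_0)$ to
$({\rm Z}_d(R),\omega_0)$. Morphisms compose and dilations are tame, so $c_d$
is monotone and conformal. Gromov's theorem gives
$c_d(\B^{2n}(1))=c_d({\rm Z}_d(1))=1$. Inequality \eqref{eq:capvol} is
Theorem~\ref{thm:main} with $V=\B^{2d}(R)$, or the preservation of volume if
$d=n$. Taking $U=\B^{2(d-1)}(1)\times\R^2$ in \eqref{eq:capvol} we get
$c_d({\rm Z}_{d-1}(1))=\infty$.
\end{proof}

\begin{remark}
The axiom $c_d({\rm Z}_{d-1}(1))=\infty$ needs less than
Theorem~\ref{thm:main}. It follows from any bound $\vol(U)\leq C_F\vol(V)$,
and such bounds are easy: in case (L), for example, one compares volume
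growth. The point of Theorem~\ref{thm:main} is that one may take $C_F=1$.
For this, connectedness is needed. Indeed
$(q,p)\mapsto(\varphi(q),p/\varphi'(q))$, with $\varphi(q)=q+\sqrt{1+q^2}$,
is a semialgebraic symplectomorphism from $\R^2$ onto a half-plane. So two
disjoint copies of $\B^{2d}(1)\times\R^2$ embed semialgebraically into one.
\end{remark}

\begin{remark}\label{rem:ell}
Let ${\rm E}(1,a)=\{\pi|z_1|^2+\pi|z_2|^2/a<1\}\subset\C^2$, where $a\geq1$.
Let $A_0(a)$ be the infimum of the numbers $\pi R^2$ such that ${\rm E}(1,a)$
embeds symplectically into $\B^4(R)$. Define $A_{\rm smooth}(a)$ and
$A_{\rm tame}(a)$ in the same way, using smooth and tame embeddings of
${\rm E}(1,a)\times\R^{2N}$ into $\B^4(R)\times\R^{2N}$. Then
\[
\max\bigl(\sqrt a,\,A_{\rm smooth}(a)\bigr)\leq A_{\rm tame}(a)\leq A_0(a).
\]
The first inequality uses Theorem~\ref{thm:main}. For the second, shrink the
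ellipsoid slightly and multiply by the identity. Let $\tau$ be the golden
ratio. One has $A_{\rm smooth}(a)=A_0(a)$ for $a\leq\tau^4$ by \cite{CH}, and
$A_0(a)=\sqrt a$ for $a\geq(17/6)^2$ by \cite{MSc}. Hence $A_{\rm tame}=A_0$
outside the interval $(\tau^4,(17/6)^2)$. By contrast,
$A_{\rm smooth}(a)=3a/(a+1)$ for $a>\tau^4$ \cite{Hi,MSi}.
\end{remark}

\begin{question}\label{q:cancel}
In the situation of Theorem~\ref{thm:main}, does every compact subset of $U$
embed symplectically into $V$? In particular, is $A_{\rm tame}=A_0$
everywhere?
\end{question}

\section{A volume inequality for embeddings of finite order}\label{sec:order}

In this section and the next we use the following notation. Points of
$\R^{2d}\times\R^{2N}$ are written $(x,w)$. The standard forms of the two
factors are $\omega'$ and $\omega''$, and $\Omega:=(\omega'')^N/N!$ is the
volume form of the second. The set $U\subset\R^{2d}$ is open,
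$V\subset[-\rho,\rho]^{2d}$ is open, and $Q:=[-s,s]^{2N}$. We are given a
symplectic embedding
\[
F=(f,g)\colon U\times O\to V\times\R^{2N},
\]
where $O$ is an open neighborhood of $Q$, and we put $g_x:=g(x,\cdot)$.
Finally we fix $x_0\in U$ and a compact set $U_0\subset U$.

Since $F$ is symplectic, $f^*\omega'+g^*\omega''=\omega'+\omega''$. Therefore,
on any submanifold of $U\times O$ on which $\omega'$ vanishes,
\begin{equation}\label{eq:expand}
g^*\Omega-\Omega=\sum_{j=1}^{N}(-1)^j\,
\frac{(f^*\omega')^j}{j!}\wedge\frac{(\omega'')^{N-j}}{(N-j)!}.
\end{equation}

\begin{theorem}\label{thm:ineq}
Suppose that $\mu:=\ord(F)$ is finite, and that every point of $U_0$ can be
joined to $x_0$ by a polygonal path in $U$ with at most $m$ segments. Then
\[
\vol(V)\geq\Bigl(1-2^{n+1}(4Nm+1)\,\frac{\mu\rho^2}{s^2}\Bigr)\vol(U_0).
\]
\end{theorem}

Set $\epsilon:=2^n\mu\rho^2/s^2$. There is nothing to prove unless
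$2(4Nm+1)\epsilon<1$, so we assume this. In particular $\epsilon<1/2$ and
$\rho<s$.

\subsection*{Key lemmas}

\begin{lemma}\label{lem:slices}
Let $x\in U$, let $I\subset U$ be a segment and let $Q'$ be a facet of $Q$.
Then
\[
\int_{\{x\}\times Q}|g^*\Omega-\Omega|\leq\epsilon\vol(Q)
\qquad\text{and}\qquad
\int_{I\times Q'}|g^*\Omega|\leq\epsilon\vol(Q).
\]
\end{lemma}

\begin{proof}
Let $P$ be $\{x\}\times Q$ or $I\times Q'$. It is a convex set of dimension
$2N$ on which $\omega'$ vanishes, so \eqref{eq:expand} holds on $P$. In the
second case $\Omega$ vanishes on $P$ too, because $\dim Q'<2N$. Thus in both
cases we have to estimate the right hand side of \eqref{eq:expand}.

It is a sum of
\[
\sum_{j\geq1}\binom dj\binom Nj\leq\binom{d+N}{N}\leq2^n
\]
forms $\pm\dd h_1\wedge\cdots\wedge\dd h_{2N}$. In each of them, for some
$j\geq1$, the map $h=(h_1,\ldots,h_{2N})$ consists of $2j$ coordinates of $f$
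and $2N-2j$ coordinates of $w$. So $h(P)$ is contained in a box of volume
\[
(2\rho)^{2j}(2s)^{2N-2j}\leq(\rho/s)^2\vol(Q).
\]
Fix $y\in\R^{2N}$. The condition that $(x,w)$ lie in the affine span of $P$,
together with the condition $h=y$, is a system of $2d+2N=2n$ affine equations
on the point $(x,w,F(x,w))\in\R^{4n}$. At a point of $h^{-1}(y)$ where $h|_P$
is regular, these equations have independent differentials along the graph of
$F$. They then define an affine subspace of dimension $2n$ which meets the
graph transversally at that point. Hence $y$ has at most $\mu$ regular
preimages in $P$. By the area formula,
\[
\int_P|\dd h_1\wedge\cdots\wedge\dd h_{2N}|\leq\mu(\rho/s)^2\vol(Q).
\]
Adding up the terms gives the lemma.
\end{proof}

For $\zeta\in\R^{2N}$ let $\deg(\zeta)$ be the sum of the signs of
$\det Dg_{x_0}$ over the regular preimages of $\zeta$ in $Q$. By the area
formula, $\deg$ is an integrable function with values in $\Z$, and
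\begin{equation}\label{eq:deg}
\int_Qg_{x_0}^*(\chi\,\Omega)=\int_{\R^{2N}}\chi(\zeta)\deg(\zeta)\,\dd\zeta
\end{equation}
for every bounded Borel function $\chi$.

\begin{lemma}\label{lem:same}
For every $x\in U_0$ and every Borel set $E\subset\R^{2N}$,
\[
\Bigl|\vol\{w\in Q:g(x,w)\in E\}-\int_E\deg\Bigr|
\leq(4Nm+1)\,\epsilon\vol(Q).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth compactly supported function on $\R^{2N}$ with
$|\chi|\leq1$. The form $\chi\,\Omega$ has top degree, so $g^*(\chi\,\Omega)$
is closed. Apply Stokes' theorem on $I\times Q$, where $I=[x',x'']$ is a
segment in $U$. The cube has $4N$ facets, so Lemma~\ref{lem:slices} gives
\[
\Bigl|\int_Qg_{x''}^*(\chi\,\Omega)-\int_Qg_{x'}^*(\chi\,\Omega)\Bigr|
\leq\int_{I\times\partial Q}|g^*\Omega|\leq4N\epsilon\vol(Q).
\]
Add these inequalities along a path from $x_0$ to $x$ with at most $m$
segments. Then use \eqref{eq:deg} at $x_0$, and the first estimate of
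Lemma~\ref{lem:slices} at $x$. We obtain
\[
\Bigl|\int_Q\chi(g(x,w))\,\dd w-\int\chi\deg\Bigr|
\leq(4Nm+1)\,\epsilon\vol(Q).
\]
Since $\chi$ is arbitrary, this bounds the total variation of the difference
between two finite signed measures: the image of the Lebesgue measure of $Q$
under $g_x$, and $\deg(\zeta)\,\dd\zeta$. Evaluate this difference on $E$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:ineq}}

Let $E:=\{\zeta:\deg(\zeta)\geq1\}$ and $T:=\int_E\deg$. Clearly
$\vol(E)\leq T$. Because $\deg$ takes integer values, it is nonpositive
outside $E$. So by \eqref{eq:deg} and Lemma~\ref{lem:slices},
\[
T\geq\int_{\R^{2N}}\deg=\int_Qg_{x_0}^*\Omega\geq(1-\epsilon)\vol(Q)
\geq\tfrac12\vol(Q).
\]
Consider the set $G:=\{(x,w)\in U_0\times Q:g(x,w)\in E\}$. By
Lemma~\ref{lem:same} and Fubini's theorem,
\begin{align*}
\vol(G)&\geq\vol(U_0)\bigl(T-(4Nm+1)\epsilon\vol(Q)\bigr)\\
&\geq\vol(U_0)\bigl(1-2(4Nm+1)\epsilon\bigr)\,T .
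\end{align*}
On the other hand $F$ is injective, preserves volume, and takes $G$ into
$V\times E$. Thus $\vol(G)\leq\vol(V)\,T$. Dividing by $T$ proves the theorem.
\qed

\medskip

For convex $U$ one may take $m=1$. This gives, with explicit errors, the
inequalities between polydisks which fail in Guth's examples.

\begin{corollary}
Let $r_1\leq\cdots\leq r_n$ and $R_1\leq\cdots\leq R_n$. If
$\prod_i\B^2(r_i)$ has a symplectic embedding of finite order $\mu$ into
$\prod_i\B^2(R_i)$, then for every $1\leq d<n$,
\[
R_1^2\cdots R_d^2\geq
\Bigl(1-2^{n+3}(4n+1)\,\frac{\mu R_d^2}{r_{d+1}^2}\Bigr)r_1^2\cdots r_d^2 .
\]
\end{corollary}

\begin{proof}
Let $U$ and $V$ be the products of the first $d$ disks. Apply
Theorem~\ref{thm:ineq} with $m=1$, $\rho=R_d$ and $s=r_{d+1}/2$, and let $U_0$
exhaust $U$.
\end{proof}

\section{Embeddings with bounded derivative}\label{sec:lip}

We keep the notation fixed at the beginning of Section~\ref{sec:order}. A
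bound on $DF$ does not bound the order. We replace Lemma~\ref{lem:slices} by
an integration by parts, at a scale between $1$ and $s$.

\begin{theorem}\label{thm:lip}
Suppose that $\theta:=\vol(V)/\vol(U_0)<1$, and that every point of $U_0$ can
be joined to $x_0$ by a path in $U$ of length at most $D$. If $L\geq1$ and
$\|DF\|\leq L$ on $U\times Q$, then
\[
s\leq C L^{6N},
\]
where $C$ depends only on $\theta,D,\rho,d$ and $N$.
\end{theorem}

\begin{proof}
The letter $C$ denotes constants depending only on $\theta,D,\rho,d,N$. Let
$\nu$ be the image under $g_{x_0}$ of the Lebesgue measure of $Q$. Tile
$\R^{2N}$ by closed cubes of side
\[
r:=C_0L^{4N},
\]
where $C_0\geq1$ will be chosen large in Steps 2 and 3. If $r>s$ we are done,
so assume $r\leq s$. Note that $r\geq L$.

For a tile $\Delta$, let $2\Delta$ be the concentric closed cube of side $2r$.
By rescaling a fixed bump function we get a smooth function
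$0\leq\chi_\Delta\leq1$ which equals $1$ on $\Delta$, is supported in
$2\Delta$, and satisfies $|\dd\chi_\Delta|\leq C/r$.

\medskip\noindent
\emph{Step 1} (\emph{The density of $\nu$ is at most about $\theta$}). For
$x\in U_0$ and $w\in Q$ we have $|g(x,w)-g(x_0,w)|\leq DL$. Given a bounded
Borel function $\chi\geq0$, let $\chi^+(\zeta)$ be its supremum on the closed
ball of radius $DL$ around $\zeta$; we use this for $\chi=\chi_\Delta$ and for
the indicator function of $2\Delta$. Since $F$ is injective and preserves
volume,
\[
\vol(U_0)\int\chi\,\dd\nu\leq\int_{U_0\times Q}\chi^+(g(x,w))\,\dd x\,\dd w
\leq\vol(V)\int\chi^+ .
\]
As $r\geq L$, this yields
\begin{equation}\label{eq:density}
\nu(2\Delta)\leq Cr^{2N},\qquad
\int\chi_\Delta\,\dd\nu\leq\theta\int\chi_\Delta+CLr^{2N-1}.
\end{equation}

\medskip\noindent
\emph{Step 2} (\emph{Away from the boundary the density is about an
integer}). Call $\Delta$ \emph{interior} if $2\Delta$ does not meet
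$g_{x_0}(\partial Q)$. For such a tile the Brouwer degree of $g_{x_0}|_Q$ is
a constant $k\in\Z$ on $2\Delta$, and
\[
\int_Qg_{x_0}^*(\chi_\Delta\Omega)=k\int\chi_\Delta .
\]
Let $\lambda'$ be the radial primitive of $\omega'$, and $f_0:=f(x_0,\cdot)$.
By \eqref{eq:expand} we have $g_{x_0}^*\Omega-\Omega=\dd\alpha$ on $Q$, where
\[
\alpha:=\sum_{j=1}^N\frac{(-1)^j}{j!\,(N-j)!}\,
f_0^*\lambda'\wedge(f_0^*\omega')^{j-1}\wedge(\omega'')^{N-j}.
\]
Because $f_0$ is bounded, $|\alpha|\leq CL^{2N-1}$. The function
$\chi_\Delta\circ g_{x_0}$ vanishes on $\partial Q$. Its differential is at
most $CL/r$ and vanishes outside $g_{x_0}^{-1}(2\Delta)$. Integrating by
parts and using \eqref{eq:density},
\begin{equation}\label{eq:integer}
\Bigl|\int\chi_\Delta\,\dd\nu-k\int\chi_\Delta\Bigr|
=\Bigl|\int_Q\dd(\chi_\Delta\circ g_{x_0})\wedge\alpha\Bigr|
\leq CL^{2N}r^{2N-1}.
\end{equation}
Since $\int\chi_\Delta\geq r^{2N}$, the estimates \eqref{eq:density} and
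\eqref{eq:integer} give $k\leq\theta+CL^{2N}/r$. If $C_0$ is large, the right
hand side is less than $1$, so $k\leq0$. Going back to \eqref{eq:integer},
\begin{equation}\label{eq:empty}
\nu(\Delta)\leq CL^{2N}r^{2N-1}\qquad\text{for every interior tile }\Delta .
\end{equation}

\medskip\noindent
\emph{Step 3} (\emph{Counting tiles}). The set $g_{x_0}(Q)$ has diameter at
most $CLs$, so it meets at most $C(Ls/r)^{2N}$ tiles. By \eqref{eq:empty},
the interior tiles have total $\nu$-measure at most $CL^{4N}s^{2N}/r$. If
$C_0$ is large, this is at most $\frac12\vol(Q)$.

The set $\partial Q$ is covered by $C(Ls/r)^{2N-1}$ sets of diameter at most
$r/L$. The image of each of them has diameter at most $r$. So there are at
most $C(Ls/r)^{2N-1}$ tiles which are not interior, and by
\eqref{eq:density} their total $\nu$-measure is at most $C(Ls)^{2N-1}r$.

The total mass of $\nu$ is $\vol(Q)=(2s)^{2N}$. Therefore
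$s^{2N}\leq C(Ls)^{2N-1}r$, and $s\leq CC_0L^{6N-1}$.
\end{proof}

\section{Guth's Lemma with controlled order}\label{sec:guth}

Guth's construction \cite{Gu} has three parts. A linear map, due to
Polterovich, wraps the domain around a torus. A second map moves it off a
point of the torus. A third embeds the product of the punctured torus and a
disk into a bounded set. We need versions of the last two which do not depend
on the size of the domain and which are piecewise definable.

For $\ell>0$ let $\mathbb T_\ell:=\R^2/\ell\Z^2$, with coordinates $(u,v)$ and
area form $\dd u\wedge\dd v$, and let $\Sigma_\ell$ be the complement of the
point $(\ell/2,\ell/2)$. Let
\[
\widetilde{\mathcal X}:=\{(u,v)\in\R^2:\dist(u,\ell\Z)\leq\ell/4\ \text{ or }\
\dist(v,\ell\Z)\leq\ell/4\}.
\]
Its image $\mathcal X$ in $\mathbb T_\ell$ is a compact subset of
$\Sigma_\ell$.

We quote the following fact \cite[Section~6]{PV}, which goes back to
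\cite{Gu,HK}: for small $\ell$ there is a symplectic embedding of
$\Sigma_\ell\times\B^2(1)$ into $\B^2(2)\times\B^2(2)$. After a dilation by
$2$ we get a number $\ell>0$, fixed from now on, and a symplectic embedding
\[
e\colon\Sigma_\ell\times\B^2(2)\to\B^2(4)\times\B^2(4)\subset\B^4(6).
\]

\begin{lemma}\label{lem:analytic}
There is a real-analytic symplectic embedding $\mathcal E$ of a neighborhood
of $\mathcal X\times\overline{\B^2(1)}$ into $\B^4(6)$.
\end{lemma}

\begin{proof}
Let $\omega$ be the product form on $\Sigma_\ell\times\B^2(2)$. The Green
function $H$ of $\mathbb T_\ell$ with pole at the puncture, normalized by
$H_{uu}+H_{vv}=1$ on $\Sigma_\ell$, is real-analytic there, and
$H_u\,\dd v-H_v\,\dd u$ is a primitive of $\dd u\wedge\dd v$. Hence $\omega$
has a real-analytic primitive $\lambda$. Let $\lambda_0$ be the radial
primitive of $\omega_0$. The form $e^*\lambda_0-\lambda$ is closed, so
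\[
e^*\lambda_0-\lambda=a\,\dd u+b\,\dd v+\dd h
\]
for some $a,b\in\R$ and some smooth function $h$.

On a compact neighborhood of $\mathcal X\times\overline{\B^2(1)}$,
approximate $e$ and $h$ in the ${\rm C}^3$ norm by real-analytic maps $e_1$
and $h_1$, for instance by trigonometric polynomials in $(u,v)$ whose
coefficients are polynomials in the other two variables. The $1$-form
\[
\sigma:=e_1^*\lambda_0-\lambda-a\,\dd u-b\,\dd v-\dd h_1
\]
is real-analytic and ${\rm C}^2$-small, and $e_1^*\omega_0=\omega+\dd\sigma$.
Moser's vector field $Z_t$, defined by
$\iota_{Z_t}(\omega+t\,\dd\sigma)=-\sigma$ for $0\leq t\leq1$, is
real-analytic and ${\rm C}^1$-small. On a smaller neighborhood its time-one
map $\phi$ is therefore defined, real-analytic and ${\rm C}^1$-close to the
identity, and $\phi^*e_1^*\omega_0=\omega$. The map $\mathcal E:=e_1\circ\phi$
is ${\rm C}^1$-close to $e$ on a compact neighborhood of
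$\mathcal X\times\overline{\B^2(1)}$. So it is an embedding into $\B^4(6)$
near that set.
\end{proof}

Choose $\kappa>0$ and a smooth function $\beta\colon\R\to\R$ such that
\begin{itemize}
\item $\beta(0)=0$ and $\beta(u+\ell)=\beta(u)+\kappa$ for all $u$;
\item $0\leq\beta'\leq1$, and $\beta'(u)=0$ when
$\dist(u,\ell\Z)\geq\ell/4$;
\item the restriction of $\beta$ to $[-\ell/2,\ell/2]$ is definable in
$\R_{\rm an,exp}$.
\end{itemize}
On $[-\ell/2,\ell/2]$ one may use a small multiple of the usual step function
built from $e^{-1/t}$, minus a constant. Note that $\kappa\leq\ell/2$. Let
\[
\gamma(p):=\eta\arctan p,\qquad \eta:=\min(1,\ell/8).
\]
Then $|\gamma|<\ell/4$, $0<\gamma'\leq1$ and $|\gamma''|\leq\gamma'$. The
function $\gamma$ is also definable in $\R_{\rm an,exp}$.

\begin{lemma}\label{lem:psi}
The equations
\begin{equation}\label{eq:gen}
q=\beta(u)+u\,\gamma'(p),\qquad v=\beta'(u)\,p+\gamma(p)
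\end{equation}
define a symplectic embedding $\Psi\colon\R^2\to\R^2$, $(q,p)\mapsto(u,v)$,
with the following properties.
\begin{itemize}
\item[{\rm(i)}] The image of $\Psi$ is contained in $\widetilde{\mathcal X}$.
\item[{\rm(ii)}] If $\Psi(z_1)-\Psi(z_2)\in\ell\Z^2$ and $|z_1-z_2|<\kappa$,
then $z_1=z_2$.
\item[{\rm(iii)}] There is $C$ such that $|\Psi(z)|\leq C(1+|z|)$ and
$\|D\Psi(z)\|\leq C(1+|z|)^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta:=\beta'(u)+\gamma'(p)$, so that $0<\delta\leq2$. As functions of
$(u,p)$, the right hand sides of \eqref{eq:gen} satisfy
$\partial_uq=\partial_pv=\delta$. The numbers $\beta(u)$ and $u\gamma'(p)$
do not have opposite signs, whence
\begin{equation}\label{eq:proper}
|q|\geq|\beta(u)|\geq\kappa\,(|u|/\ell-1).
\end{equation}
So $(u,p)\mapsto(q,p)$ is a diffeomorphism of $\R^2$, while
$(u,p)\mapsto(u,v)$ is injective. Thus $\Psi$ is well defined, smooth and
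injective. It is symplectic because
$\dd q\wedge\dd p=\delta\,\dd u\wedge\dd p=\dd u\wedge\dd v$.

If $\dist(u,\ell\Z)\geq\ell/4$ then $|v|=|\gamma(p)|<\ell/4$. This proves (i).

For (ii), write $z_k=(q_k,p_k)$ and $\Psi(z_k)=(u_k,v_k)$, and suppose that
$u_2-u_1=i\ell$ and $v_2-v_1=j\ell$ with $i,j\in\Z$. Then
$\beta'(u_1)=\beta'(u_2)$, so $v_1$ and $v_2$ are the values at $p_1$ and
$p_2$ of one function whose derivative lies in $(0,2]$. If $j\neq0$ we get
$|p_2-p_1|\geq\ell/2\geq\kappa$, which is excluded. So $j=0$ and $p_1=p_2$.
Now $q_2-q_1=i\,(\kappa+\ell\gamma'(p_1))$, which forces $i=0$ and $z_1=z_2$.

The first bound in (iii) follows from \eqref{eq:proper} and $|v|\leq2|p|$.
For the second, differentiate \eqref{eq:gen}:
\[
\dd u=\frac{\dd q-u\,\gamma''(p)\,\dd p}{\delta},\qquad
\dd v=\beta''(u)\,p\,\dd u+\delta\,\dd p .
\]
It remains to note that $1/\delta\leq(1+p^2)/\eta$, that
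$|\gamma''|/\delta\leq1$, and that $\beta''$ is bounded.
\end{proof}

\section{Proof of Theorems~\ref{thm:lower} and~\ref{thm:upper}}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $\rho$ with $V\subset[-\rho,\rho]^{2d}$, a point $x_0\in U$, and a
compact set $U_0\subset U$ with $\theta:=\vol(V)/\vol(U_0)<1$. Since $U$ is
open and connected, each of its points is joined to $x_0$ by a polygonal path
in $U$, and one more short segment reaches all nearby points. By compactness
there are $m$ and $D$ such that every point of $U_0$ is joined to $x_0$ by a
polygonal path in $U$ with at most $m$ segments and length at most $D$.

The ball $\B^{2N}(S)$ contains the cube $[-s,s]^{2N}$ with $s=S/(2\sqrt N)$.
Theorem~\ref{thm:ineq} gives
\[
\ord(F)\geq\frac{(1-\theta)\,s^2}{2^{n+1}(4Nm+1)\rho^2}.
\]
Since $F$ preserves volume, $\sup\|DF\|\geq1$. Theorem~\ref{thm:lip} then
gives $\sup\|DF\|\geq(s/C)^{1/(6N)}$.
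\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We identify $\R^2$ with $\C$ and denote a point of the domain by
$(z_0,z,w,\hat w)$, where $z_0\in\B^2(1)$, $z\in\B^2(M)$, $w\in\C$ and
$\hat w\in\C^{N-1}$. Constants $C$ may depend on $M$ and $N$.

\medskip\noindent
\emph{Step 1} (\emph{The embedding}). Choose $t$ with $\cosh t>2M/\kappa$ and
set
\[
z':=z\cosh t+\bar w\sinh t,\qquad w':=w\cosh t+\bar z\sinh t .
\]
Complex conjugation reverses the area form and $\cosh^2t-\sinh^2t=1$, so the
linear map $(z,w)\mapsto(z',w')$ is symplectic. Eliminating $w$,
\begin{equation}\label{eq:slice}
z'=\frac{z+\overline{w'}\sinh t}{\cosh t}.
\end{equation}
Let $[\Psi(z')]\in\mathcal X$ be the class of $\Psi(z')$ modulo $\ell\Z^2$,
and define
\[
F(z_0,z,w,\hat w):=\bigl(\mathcal E([\Psi(z')],z_0),\,w',\,\hat w\bigr)
\in\B^4(6)\times\R^{2N}.
\]
This map preserves the symplectic form. Suppose that two points have the same
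image. Then they have the same $z_0$, $w'$, $\hat w$ and $[\Psi(z')]$. By
\eqref{eq:slice} their values of $z'$ differ by at most $2M/\cosh t<\kappa$,
so by Lemma~\ref{lem:psi}(ii) these values agree. The two points are
therefore equal, and $F$ is a symplectic embedding.

\medskip\noindent
\emph{Step 2} (\emph{The derivative}). On the domain of $F_S$ we have
$|z'|\leq CS$. The derivative of $\mathcal E$ is bounded on the compact set
$\mathcal X\times\overline{\B^2(1)}$. So $\|DF_S\|\leq CS^3$ by
Lemma~\ref{lem:psi}(iii).

\medskip\noindent
\emph{Step 3} (\emph{The order}). For $(i,j)\in\Z^2$ let $\Gamma_{ij}$ be the
part of the graph of $F$ on which $\Psi(z')$ lies in the square
$(i\ell,j\ell)+[-\ell/2,\ell/2]^2$. By Lemma~\ref{lem:psi}(iii), the graph of
$F_S$ is covered by at most $CS^2$ of these sets.

Write $z'=(q,p)$. A point of $\Gamma_{ij}$ is described by the linear
equations for $z'$, $w'$ and $\hat w$, and by the existence of
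$(u,v)\in\widetilde{\mathcal X}\cap[-\ell/2,\ell/2]^2$ such that
\[
q=i\kappa+\beta(u)+(i\ell+u)\,\gamma'(p),\qquad
j\ell+v=\beta'(u)\,p+\gamma(p),
\]
and such that the first four coordinates of the image point are
$\mathcal E([u,v],z_0)$. These conditions make sense for real $i$ and $j$.
They involve $\beta$ on one period, the function $\gamma$, and a
real-analytic map on a compact semialgebraic set. Hence the sets
$\Gamma_{ij}$ belong to one family definable in $\R_{\rm an,exp}$. By uniform
finiteness there is $C$ such that $\Gamma_{ij}\cap A$ has at most $C$
isolated points, for all $i$, $j$ and all affine subspaces $A$. A point where
the graph of $F_S$ meets $A$ transversally is isolated in every
$\Gamma_{ij}\cap A$ which contains it. We conclude that $\ord(F_S)\leq CS^2$.
\end{proof}

\end{document}
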